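\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\E{\mathbb E}
\def\X{\mathcal X}\def\M{\mathcal M}\def\T{\mathcal T}\def\RR{\mathcal R}
\def\F{\mathcal F}\def\B{\mathcal B}
\def\d{\,\mathrm d}\def\e{\mathrm e}\def\eps{\varepsilon}
\def\id{\mathsf{id}}\def\Rad{\mathrm{Rad}}\def\CM{\mathrm{CM}}
\def\aco{\operatorname{aco}}\def\k{\mathbf k}\def\l{\langle}\def\r{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Multilinear multipliers on UMD tuples]{Multilinear multipliers on arbitrary tuples of UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
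We find a necessary and sufficient condition for the operator-valued Coifman--Meyer theorem on a tuple of UMD spaces, in every dimension and degree of linearity. The condition is an inequality for triangular sums of Rademacher sequences. It replaces the Rademacher maximal function (RMF) and H\"older structure assumptions of earlier work, and it also decides when all scalar multilinear Calder\'on--Zygmund operators extend. For trilinear operators it is not automatic: the Coifman--Meyer theorem fails on $\ell^4$. A tuple of infinite-dimensional UMD spaces satisfies the theorem for all bounded forms exactly when the reciprocals of any four of its cotype indices add up to more than one. We also obtain the sharp growth in the number of scales on general UMD tuples. Finally, we prove that every UMD space has the RMF property of Hyt\"onen, McIntosh and Portal.
\end{abstract}

\maketitle

\section{Introduction}

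Our first aim is to determine when the multiplier theorem of Coifman and Meyer \cite{CM} holds for functions with values in UMD spaces. In the linear case, the UMD property suffices for scalar symbols \cite{Bou}, and $\RR$-boundedness is the only further requirement for operator-valued ones \cite{Weis}. Di Plinio and Ou \cite[Theorem 1]{DO} proved a bilinear operator-valued theorem on the line, under an additional RMF assumption on the spaces. That assumption has since been removed for bilinear operators \cite{DLMV1,DLMV2}, but the known $n$-linear results with $n\geq3$ all need extra structure. One would like the theorem to hold for all UMD spaces and all bounded multilinear forms on them. This turns out to be false, and the threshold can be located exactly.

\begin{corollary}\label{cor1}
Let $\X$ be an infinite-dimensional UMD space and $n\geq3$. All scalar $n$-linear Coifman--Meyer multipliers extend boundedly to $\X$-valued functions, with respect to every bounded $(n+1)$-linear form on $\X$, if and only if $\X$ has cotype $q$ for some $q<4$. For the bounded form
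\begin{equation}\label{l4}
\id[x^1,x^2,x^3,x^4]=\sum_{j\neq k}\frac{x^1_k\,x^2_k\,x^3_j\,x^4_j}{k-j},\qquad x^i\in\ell^4,
\end{equation}
the extension of some smooth homogeneous multiplier is unbounded.
\end{corollary}

Our second aim is to settle the status of the RMF assumption itself. We show that it follows from UMD in its original form, but not in the form-dependent version of \cite{DO}.

\subsection{An operator-valued Coifman--Meyer theorem}
The main result is Theorem \ref{T1} in Section \ref{SecCM}. Let $\M$ be a family of $(n+1)$-linear forms on UMD spaces, and consider the symbols $m$ whose normalized derivatives $|\xi|^{|\alpha|}\partial^\alpha m(\xi)$ lie in the closed absolutely convex hull of $\M$. All of them give bounded multipliers if and only if $\M$ is \emph{triangularly $\RR$-bounded}. In that case the full range of $L^p$ estimates holds, including the weak endpoint. For $n=3$, the new requirement is that
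\[
\sum_k\Big|\sum_{j<k}\Lambda_k[x^1_k,x^2_k,x^3_j,x^4_j]\Big|\lesssim\prod_{i=1}^4\|x^i\|_{\Rad},\qquad\Lambda_k\in\M,
\]
together with its permutations. No maximal function is involved.

The closest earlier work is by Di Plinio, Li, Martikainen and Vuorinen. In \cite{DLMV1} they extend scalar Calder\'on--Zygmund operators to \emph{UMD H\"older tuples}, which include H\"older tuples of noncommutative $L^p$ spaces, and to tuples with at most three nonscalar spaces. In \cite{DLMV2} they prove operator-valued $T(1)$ theorems, free of RMF when $n=2$ and under a multilinear RMF condition when $n\geq3$. For $n=2$ our condition is their $\RR$-boundedness, so sufficiency is then essentially theirs. For $n\geq3$ we are not aware of an earlier characterization or counterexample. Being necessary, our condition is implied by any hypothesis on $\M$ that yields the same conclusion.

Theorem \ref{T2} identifies the tuples of spaces on which the triangular condition is automatic, and measures its failure elsewhere.

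\begin{corollary}\label{cor2}
On any tuple of UMD spaces with a bounded form, a scalar $n$-linear Coifman--Meyer multiplier supported in $K\geq2$ dyadic annuli has norm $O\big((\log K)^{\lfloor(n-1)/2\rfloor}\big)$. The exponent cannot be lowered, already on $\ell^{n+1}$.
\end{corollary}

Theorem \ref{T3} shows that the same condition governs all scalar Calder\'on--Zygmund operators. We do not treat operator-valued kernels of non-convolution type, and we do not optimize the smoothness of the symbol.

The proof of sufficiency rests on an identity that expresses a tensor product of martingales at an intermediate time through terminal values and future increments. It comes from the stochastic exponential of Dol\'eans-Dade \cite{Dol} and is related to the identities of Segall and Kailath \cite{SK}. The use of adaptedness to avoid RMF has precedents; see \cite{DLMV1} and the discussion in \cite{HK}. Necessity is proved by testing on lacunary sums, as in the linear result of Cl\'ement and Pr\"uss \cite{CP}. The counterexamples use the unboundedness of triangular truncation \cite{KP}, and the positive cotype criterion uses Young's integration argument \cite{Young}.

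\subsection*{The UMD and RMF assumptions}
The RMF property was introduced by Hyt\"onen, McIntosh and Portal \cite{HMP}, who verified it for spaces of type 2, UMD lattices and reflexive noncommutative $L^p$ spaces. Whether it follows from UMD is recorded as an open problem in \cite{Kem,Lor}. Theorem \ref{T4} answers this affirmatively, for arbitrary filtrations and for the nontangential version of \cite{DO}. Theorem 1 of \cite{DO} assumes a variant of RMF that depends on a trilinear form. Remark \ref{remRMF} shows that this variant can fail for UMD lattices.

\subsection*{Structure}
Section \ref{SecR} defines triangular $\RR$-boundedness. Section \ref{SecPP} states two paraproduct estimates, which are proved in Section \ref{SecPPpf}. Theorems \ref{T1}--\ref{T3} are stated in Section \ref{SecCM}, where the corollaries are derived. Theorem \ref{T1} is proved in Sections \ref{SecDec} and \ref{SecLac}, and Theorems \ref{T2} and \ref{T3} in Sections \ref{SecCot} and \ref{SecCZ}. Section \ref{SecRMF} concerns the RMF property.

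\section{Triangular $\RR$-boundedness}\label{SecR}

Throughout, $N=n+1\geq3$, the spaces $\X_1,\dots,\X_N$ are complex UMD spaces, and $\B$ is the space of bounded $N$-linear forms on them. A \emph{H\"older tuple} satisfies $1<p_i<\infty$ and $\sum_{i=1}^N1/p_i=1$. Implied constants may depend on $d$, $N$, the exponents and the spaces. We write $\e(t)=\exp(2\pi\sqrt{-1}\,t)$ and $\|x\|_\Rad=(\E\|\sum_k\eps_kx_k\|^2)^{1/2}$, where the $\eps_k$ are independent signs. We use freely the Kahane--Khintchine inequality, the contraction principle, and the fact that UMD spaces are reflexive, $K$-convex and of finite cotype \cite{HNVW}.

A \emph{pattern} is a list $\pi=(B_0,\dots,B_r)$, $r\geq0$, of disjoint subsets of $\{1,\dots,N\}$ with at least two elements each. It is \emph{simple} if all $B_s$ are pairs. \emph{Data} of length $K$ for $\pi$ consist of a sequence $x^i=(x^i_k)_{k=1}^K$ in $\X_i$ for each $i\in\bigcup_sB_s$, and a single vector $x^i\in\X_i$ for each other $i$. Put
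\[
\|x\|_\pi=\prod_{i\in\bigcup B_s}\|x^i\|_\Rad\prod_{i\notin\bigcup B_s}\|x^i\|.
\]
For $\k=(k_0,\dots,k_r)$, let $x_\k$ be the $N$-tuple whose $i$-th entry is $x^i_{k_s}$ if $i\in B_s$, and $x^i$ if $i$ lies in no block.

For $\M\subset\B$, let $\T_K(\M)$ be the least $C$ such that
\begin{equation}\label{tri}
\sum_{k_0=1}^K\Big|\sum_{k_1,\dots,k_r<k_0}\Lambda_{k_0}[x_\k]\Big|\leq C\|x\|_\pi
\end{equation}
for all simple patterns, all data of length $K$, and all $\Lambda_1,\dots,\Lambda_K\in\M$. We call $\M$ \emph{triangularly $\RR$-bounded} if $\T(\M):=\sup_K\T_K(\M)$ is finite. Let $\RR(\M)$ be defined like $\T(\M)$, using only patterns with $r=0$. Both $\RR(\M)$ and $\T_K(\M)$ dominate $\sup_{\Lambda\in\M}\|\Lambda\|$. The identity
\begin{equation}\label{diag}
\sum_kx_k\otimes x'_k=\E\Big(\sum_k\eps_kx_k\Big)\otimes\Big(\sum_k\eps_kx'_k\Big)
\end{equation}
and the contraction principle give $\RR(\{\id\})\leq2\|\id\|$ for a single form $\id$.

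If $N=3$, then $\T=\RR$. The randomized boundedness assumed in \cite{DO} implies $\RR(\M)<\infty$, as one sees by taking one of the three sequences there to be constant.

Let $\aco\M$ be the closure of the absolutely convex hull of $\M$ under pointwise convergence.

\begin{lemma}\label{blocks}
Inequality \eqref{tri} holds with $C=\T_K(\M)$ for all patterns and all $\Lambda_k\in\aco\M$. It also holds with the inner sum taken over $k_1,\dots,k_r>k_0$.
\end{lemma}

\begin{proof}
Convexity handles $\aco\M$, and reversing the order of the indices gives the last assertion. For a general pattern, choose pairs $B_s'\subset B_s$ and elements $i_s\in B_s'$. With independent signs $\eps^i_k$, set
\[
y^i=\sum_k\eps_k^ix^i_k\quad(i\in B_s\setminus B_s'),\qquad y^{i_s}_k=x^{i_s}_k\prod_{i\in B_s\setminus B'_s}\eps^i_k,
\]
and $y^i=x^i$ otherwise. These are data for the simple pattern $\pi'=(B_s')$. They satisfy $\Lambda[x_\k]=\E\Lambda[y_\k]$ and $\E\|y\|_{\pi'}\leq\|x\|_\pi$.
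\end{proof}

\section{The model paraproducts}\label{SecPP}

All functions below have values in finite-dimensional subspaces. Fix a H\"older tuple and $\M\subset\B$. The first estimate concerns a $\sigma$-finite filtration $\F_1\subset\dots\subset\F_K$ on a measure space $(\Omega,\mu)$, with conditional expectations $E_k$.

\begin{proposition}\label{mart}
Let $S\subset\{1,\dots,N\}$ have at least two elements. Let $g^i_k\in L^{p_i}(\Omega;\X_i)$ be $\F_k$-measurable, and assume that $g^i_k=E_kg^i_K$ for $i\notin S$. Then, for $\Lambda_k\in\aco\M$,
\[
\Big|\sum_{k=1}^K\int\Lambda_k[g^1_k,\dots,g^N_k]\d\mu\Big|\lesssim\T_K(\M)\prod_{i\in S}\|g^i\|_{L^{p_i}(\Rad)}\prod_{i\notin S}\|g^i_K\|_{p_i}.
\]
\end{proposition}

The second estimate is its Euclidean counterpart. For $\phi\in\mathcal S(\R^d)$ put $\phi_k=2^{kd}\phi(2^k\cdot)$ and
\[
\|\phi\|_*=\max_{|\alpha|\leq d}\sup_\xi\,(1+|\xi|)^{d+1}|\partial^\alpha\widehat\phi(\xi)|,\qquad\widehat\phi(\xi)=\int\phi(x)\e(-x\cdot\xi)\d x.
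\]
Note that $\|\phi(\cdot+z)\|_*\lesssim(1+|z|)^d\|\phi\|_*$.

\begin{proposition}\label{model}
Let $F\subset\Z$ have $K$ elements, and let $\Lambda_k\in\aco\M$. Suppose that at least two of $\phi^1,\dots,\phi^N\in\mathcal S(\R^d)$ have mean zero. Then, for $f_i\in\mathcal S(\R^d)\otimes\X_i$,
\[
\Big|\sum_{k\in F}\int_{\R^d}\Lambda_k[\phi^1_k*f_1,\dots,\phi^N_k*f_N]\d x\Big|\lesssim\T_K(\M)\prod_{i=1}^N\|\phi^i\|_*\|f_i\|_{p_i}.
\]
\end{proposition}

\section{The Coifman--Meyer theorem in UMD spaces}\label{SecCM}

Let $\Gamma=\{\xi\in(\R^d)^N:\sum_i\xi_i=0\}$, with coordinates $\xi_1,\dots,\xi_n$, and let $L=n(nd+2)$. For a nonempty bounded $\M\subset\B$, the class $\CM(\M)$ consists of the $m\in C^L(\Gamma\setminus\{0\};\B)$ with
\[
|\xi|^{|\alpha|}\partial^\alpha m(\xi)\in\aco\M,\qquad\xi\neq0,\ |\alpha|\leq L.
\]
The subclass $\CM_K(\M)$ consists of those supported in a union of $K$ annuli $\{2^k\leq|\xi|\leq2^{k+1}\}$, $k\in\Z$. For $f_i\in\mathcal S(\R^d)\otimes\X_i$, define $\Lambda_m$ and the $\X_N^*$-valued operator $T_m$ by
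\[
\Lambda_m(f_1,\dots,f_N)=\int_\Gamma m(\xi)[\widehat f_1(\xi_1),\dots,\widehat f_N(\xi_N)]\d\xi=\int_{\R^d}\l T_m(f_1,\dots,f_n),f_N\r\d x.
\]
Given a H\"older tuple, $\|\Lambda_m\|$ denotes the norm on $\prod_iL^{p_i}(\R^d;\X_i)$.

\begin{theorem}\label{T1}
For every H\"older tuple and every $K\geq1$,
\begin{equation}\label{equiv}
\sup_{m\in\CM(\M)}\|\Lambda_m\|\sim\T(\M),\qquad\sup_{m\in\CM_K(\M)}\|\Lambda_m\|\sim\T_K(\M).
\end{equation}
If $\T(\M)<\infty$, then every $m\in\CM(\M)$ satisfies
\begin{align}
\|T_m(f_1,\dots,f_n)\|_{L^p(\X_N^*)}&\lesssim\T(\M)\prod_{i=1}^n\|f_i\|_{L^{p_i}(\X_i)},\label{strong}\\
\|T_m(f_1,\dots,f_n)\|_{L^{1/n,\infty}(\X_N^*)}&\lesssim\T(\M)\prod_{i=1}^n\|f_i\|_{L^1(\X_i)},\label{weak}
\end{align}
whenever $1<p_1,\dots,p_n\leq\infty$ and $1/p=\sum_{i\leq n}1/p_i>0$.

If $\T(\M)=\infty$, then for every H\"older tuple some $m\in\CM(\M)$ has $\|\Lambda_m\|=\infty$. When $\M=\{\id\}$, it can be taken to be $\id$ times a smooth scalar function homogeneous of degree zero.
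\end{theorem}

The hypothesis is symmetric in the $N$ spaces, so the other adjoints obey the same estimates. Next, let $q(\X)$ be the infimum of the $q\geq2$ for which $\X$ has cotype $q$.

\begin{theorem}\label{T2}
Let $N\geq4$ and let all $\X_i$ be infinite-dimensional. The following are equivalent.
\begin{itemize}
\item[(a)] $\sum_{i\in I}1/q(\X_i)>1$ for every set $I$ of four indices.
\item[(b)] $\T(\M)\lesssim\RR(\M)$ for every $\M\subset\B$.
\item[(c)] $\T(\{\id\})<\infty$ for every $\id\in\B$.
\end{itemize}
For arbitrary $\X_i$, $N\geq3$ and $K\geq2$,
\begin{equation}\label{log}
\T_K(\M)\lesssim(\log K)^{\lfloor N/2\rfloor-1}\RR(\M).
\end{equation}
If all $\X_i$ are infinite-dimensional and $q(\X_i)\geq N$, this order of growth is attained, for each $K$, by a single form.
\end{theorem}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Apply Theorems \ref{T1} and \ref{T2} with $\M=\{\id\}$. For the example, recall that the discrete Hilbert transform $(Hu)_k=\sum_{j\neq k}u_j/(k-j)$ is bounded on $\ell^v$ for $1<v<\infty$. The case $v=2$ shows that \eqref{l4} is bounded. Take the pattern $(\{1,2\},\{3,4\})$ and let $x^i_k$ be the $k$-th unit vector. The left side of \eqref{tri} is $\sum_{j<k\leq K}(k-j)^{-1}\sim K\log K$, whereas $\|x\|_\pi=K$.
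\end{proof}

Finally, let $T$ be a scalar $n$-linear Calder\'on--Zygmund operator \cite{GT}. Thus $T$ has a kernel with the standard size and H\"older bounds, and is bounded for some H\"older tuple. Given $\id\in\B$, its \emph{extension} is the form on $\prod_i(L^\infty_c\otimes\X_i)$ determined by
\[
(h_1x^1,\dots,h_Nx^N)\mapsto\l T(h_1,\dots,h_n),h_N\r\,\id[x^1,\dots,x^N].
\]

\begin{theorem}\label{T3}
Fix a H\"older tuple. The extensions of all $n$-linear Calder\'on--Zygmund operators are bounded on $\prod_iL^{p_i}(\R^d;\X_i)$ if and only if $\T(\{\id\})<\infty$.
\end{theorem}

\section{Proof of Propositions \ref{mart} and \ref{model}}\label{SecPPpf}

\begin{proof}[Proof of Proposition \ref{mart}]
Let $S^c$ be the complement of $S$. For $i\in S^c$ put $d^i_1=0$ and $d^i_j=g^i_j-g^i_{j-1}$ for $j\geq2$. We claim that
\begin{equation}\label{key}
\bigotimes_{i\in S^c}g^i_k=E_k\sum_{\mathcal P}c_{\mathcal P}\bigotimes_{\{i\}\in\mathcal P}g^i_K\otimes\bigotimes_{\substack{B\in\mathcal P\\|B|\geq2}}\Big(\sum_{j>k}\bigotimes_{i\in B}d^i_j\Big).
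\end{equation}
Here $\mathcal P$ runs over the partitions of $S^c$, the coefficient is $c_{\mathcal P}=\prod_{B\in\mathcal P}(-1)^{|B|-1}(|B|-1)!$, and each tensor factor is placed in its own slot.

By expanding in bases, it suffices to prove \eqref{key} for scalar martingales. Take commuting variables $t_i$, $i\in S^c$, with $t_i^2=0$, so that the power series below terminate. Put $G_k=\sum_it_ig^i_k$ and $D_j=\sum_it_id^i_j$. Then
\begin{equation}\label{expo}
\exp\Big(G_K+\sum_{j>k}\big(\log(1+D_j)-D_j\big)\Big)=\exp(G_k)\prod_{j>k}(1+D_j).
\end{equation}
Each coefficient is a sum of products with at most one factor for each $i$, so by H\"older's inequality its conditional expectations are defined. Since $E_{j-1}D_j=0$, applying $E_k$ to the right side gives $\exp(G_k)$. The exponent on the left equals
\[
\sum_it_ig^i_K+\sum_{|B|\geq2}(-1)^{|B|-1}(|B|-1)!\sum_{j>k}\prod_{i\in B}t_id^i_j.
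\]
Comparing the coefficients of $\prod_{i\in S^c}t_i$ proves \eqref{key}.

Insert \eqref{key} in $\int\Lambda_k[g^1_k,\dots,g^N_k]\d\mu$. The remaining entries are $\F_k$-measurable, so $E_k$ can be dropped. Fix $\mathcal P$, let $B_1,\dots,B_r$ be its blocks with at least two elements, and put $B_0=S$. Apart from the factor $c_{\mathcal P}$, the contribution of $\mathcal P$ is
\[
\int\sum_{k_0}\sum_{k_1,\dots,k_r>k_0}\Lambda_{k_0}[x_\k(\omega)]\d\mu(\omega).
\]
The data are the sequences $g^i(\omega)$ for $i\in S$, the sequences $d^i(\omega)$ for $i\in B_1\cup\dots\cup B_r$, and the vectors $g^i_K(\omega)$ for the other $i$. Apply Lemma \ref{blocks} at each $\omega$, then H\"older's inequality, and finally the UMD estimate $\|d^i\|_{L^{p_i}(\Rad)}\lesssim\|g^i_K\|_{p_i}$.
\end{proof}

For the second proposition we use the Mihlin theorem in a UMD space $\X$ \cite[Theorem 5.5.10]{HNVW}. It says that a scalar symbol $\sigma$ with $|\xi|^{|\alpha|}|\partial^\alpha\sigma(\xi)|\leq1$ for $|\alpha|\leq d$ is a multiplier of $L^p(\R^d;\X)$, $1<p<\infty$, with norm $\lesssim1$. Let $\psi^{(k)}$, $k\in F$, have mean zero and $\|\psi^{(k)}\|_*\leq1$. For $|\alpha|\leq d$, the $k$-th term of $\sum_k\eps_k\widehat{\psi^{(k)}}(2^{-k}\xi)$ contributes $O(\min\{2^{-k}|\xi|,2^k|\xi|^{-1}\})$ to $|\xi|^{|\alpha|}\partial^\alpha\sigma$. Hence, for mean zero $\psi^{(k)}$,
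\begin{equation}\label{LP}
\big\|(\psi^{(k)}_k*f)_{k\in F}\big\|_{L^p(\Rad)}\lesssim\sup_k\|\psi^{(k)}\|_*\,\|f\|_p.
\end{equation}

We also need a variant of the usual heat martingale. Let $U_j$, $j\in\Z$, be independent and uniform on $[-1,1]^d$, and put
\[
Z_k=\sum_{j>k}2^{-j}U_j,\qquad W_k=Z_{\min F}-Z_k\quad(k\in F).
\]
The Fourier transform of the law of $Z_0$ is an infinite product of sinc functions and decays rapidly. So $Z_0$ has an even density $\rho\in C_c^\infty$, the variable $Z_k$ has density $\rho_k$, and $|2^kZ_k|\leq\sqrt d$. On the product of $\R^d$ with the probability space, let $\F_k$ be generated by $x$ and the $U_j$ with $j\leq k$. Then $W_k$ is $\F_k$-measurable and
\begin{equation}\label{heat}
\rho_k*f(x+W_k)=E_k\big[f(x+Z_{\min F})\big],\qquad k\in F.
\end{equation}

\begin{proof}[Proof of Proposition \ref{model}]
Write $\phi^i=\widehat{\phi^i}(0)\rho+\psi^i$. Then $\psi^i$ has mean zero and $\|\psi^i\|_*\lesssim\|\phi^i\|_*$. After expanding, we may assume that $\phi^i$ has mean zero for $i$ in a set $S$ with $|S|\geq2$, and that $\phi^i=\rho$ for $i\notin S$.

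Put $g^i_k=\phi^i_k*f_i(x+W_k)$. By translation invariance, the sum to be estimated is the sum in Proposition \ref{mart}, indexed by $F$. For $i\notin S$, \eqref{heat} shows that $g^i$ is a martingale bounded in $L^{p_i}$ by $\|f_i\|_{p_i}$. For $i\in S$, fix the $U_j$ and translate $x$ by $-Z_{\min F}$. This turns $g^i_k$ into $\psi^{(k)}_k*f_i$ with $\psi^{(k)}=\phi^i(\cdot-2^kZ_k)$. By \eqref{LP}, $\|g^i\|_{L^{p_i}(\Rad)}\lesssim\|\phi^i\|_*\|f_i\|_{p_i}$. Proposition \ref{mart} now applies.
\end{proof}

\section{Decomposition into model paraproducts}\label{SecDec}

Here we prove the upper bounds in Theorem \ref{T1}.

\subsection{H\"older tuples}
Every $\xi\in\Gamma\setminus\{0\}$ has two entries larger than $|\xi|/N^2$. So there is a partition of unity $1=\sum_{k\in\Z}\sum_B\theta_B(2^{-k}\xi)$, where $B$ runs over pairs and $\theta_B\in C_c^\infty(\Gamma)$ is supported in
\[
\{1/2<|\xi|<2,\ \xi_i\neq0\text{ for }i\in B\}.
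\]
For $m\in\CM(\M)$ and finite $F\subset\Z$, put $m_k=m\sum_B\theta_B(2^{-k}\cdot)$ and $m_F=\sum_{k\in F}m_k$. Define
\[
w_{k,B}(z)=\int_\Gamma m(2^k\xi)\theta_B(\xi)\e(-z\cdot\xi)\d\xi,\qquad z\in(\R^d)^n.
\]
Integration by parts shows that $(1+|z|)^Lw_{k,B}(z)$ and $(1+|z|)^L\partial_{z}w_{k,B}(z)$ lie in a fixed multiple of $\aco\M$.

Choose $\phi^{i,B}$ with $\widehat{\phi^{i,B}}\in C_c^\infty$ equal to $1$ on the $i$-th projection of the support of $\theta_B$, and vanishing at $0$ if $i\in B$. Put $z_N=0$ and $\phi^{i,B,z}=\phi^{i,B}(\cdot+z_i)$. Fourier inversion gives
\[
\Lambda_{m_F}(f_1,\dots,f_N)=\sum_B\int_{\R^{nd}}\sum_{k\in F}\int_{\R^d}w_{k,B}(z)\big[\phi^{1,B,z}_k*f_1,\dots,\phi^{N,B,z}_k*f_N\big]\d x\d z.
\]
Since $L>2nd$, Proposition \ref{model} yields
\begin{equation}\label{mF}
\|\Lambda_{m_F}\|\lesssim\T_{|F|}(\M)\int(1+|z|)^{nd-L}\d z\lesssim\T_{|F|}(\M).
\end{equation}
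If $m\in\CM_K(\M)$, then $m=m_F+m_{F'}$ with $|F|,|F'|\leq K$. In general $\Lambda_{m_F}(f_1,\dots,f_N)\to\Lambda_m(f_1,\dots,f_N)$ as $F\uparrow\Z$. This proves the upper bounds in \eqref{equiv}.

\subsection{The full range}
The arguments for \eqref{weak} and \eqref{strong} are the standard ones of \cite{GT,LOPTT}; we include them because the kernel is operator-valued. Normalize $\T(\M)=1$. By Fatou's lemma it suffices to treat $T=T_{m_F}$ uniformly in $F$. Let $\omega(x)=(1+|x|)^{-nd-2}$ and $\omega_k=2^{kd}\omega(2^k\cdot)$. The operator $T_{m_k}$ has kernel $\mathsf K_k(x-y_1,\dots,x-y_n)$, where $\mathsf K_k(z)=2^{knd}\sum_Bw_{k,B}(-2^kz)$. Thus
\begin{equation}\label{ker}
\|\mathsf K_k(z)\|+2^{-k}\|\nabla\mathsf K_k(z)\|\lesssim\prod_{i=1}^n\omega_k(z_i).
\end{equation}
Let $Mf$ denote the uncentered maximal function of $\|f(\cdot)\|$.

For \eqref{weak}, let $\|f_i\|_1=1$ and $t>0$. The open set $O=\bigcup_i\{Mf_i>t\}$ has measure $\lesssim1/t$. Use its Whitney cubes $Q$ to write $f_i=g_i+b_i$, where $b_i=\sum_Qb_{i,Q}$ and $b_{i,Q}=(f_i-\l f_i\r_Q)\mathbf 1_Q$. Then $\|g_i\|_\infty\lesssim t$ and $\|g_i\|_1\leq1$. By \eqref{mF} with all $p_i=N$ and Chebyshev's inequality,
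\[
|\{\|T(g_1,\dots,g_n)\|>t^n\}|\lesssim1/t.
\]
The remainder is $\sum_iT(g_1,\dots,g_{i-1},b_i,f_{i+1},\dots,f_n)$. For $x\notin O$, both $\omega_k*\|f_j\|(x)$ and $\omega_k*\|g_j\|(x)$ are $O(t)$. So \eqref{ker} and the cancellation of $b_{i,Q}$ bound its contribution at $x$ by a multiple of
\[
t^{n-1}\|b_{i,Q}\|_1\sum_k2^k\ell(Q)\,\omega_k(x-c_Q)\lesssim t^{n-1}\|b_{i,Q}\|_1\frac{\ell(Q)}{|x-c_Q|^{d+1}}.
\]
The remainder therefore has integral $O(t^{n-1})$ off $O$, and exceeds $t^n$ on a set of measure $O(1/t)$. This is \eqref{weak}, and it holds for all integrable $f_i$.

For \eqref{strong}, let $Q$ be a cube of side $\ell$ and let $x,x_0\in Q$. For any $f$,
\begin{align*}
\omega_k*\|f\|(x)&\lesssim(1+2^k\ell)^dMf(x_0),\\
\omega_k*\|f\mathbf 1_{(3Q)^c}\|(x)&\lesssim(1+2^k\ell)^{d-nd-2}Mf(x_0).
\end{align*}
Put $h=T(f_1,\dots,f_n)-T(f_1\mathbf 1_{3Q},\dots,f_n\mathbf 1_{3Q})$. It is a sum of terms with at least one entry supported off $3Q$. Hence, on $Q$,
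\[
\|\nabla h\|\lesssim\sum_k2^k(1+2^k\ell)^{-2}\prod_iMf_i(x_0)\lesssim\ell^{-1}\prod_iMf_i(x_0).
\]
Let $\delta=1/(2n)$ and $u=\|T(f_1,\dots,f_n)\|^\delta$. The last bound, together with \eqref{weak} and Kolmogorov's inequality for the local part, gives the sharp function estimate $u^\#\lesssim\prod_i(Mf_i)^\delta$. By \eqref{ker}, $u\in L^{p/\delta}$. The Fefferman--Stein inequality $\|u\|_{p/\delta}\lesssim\|u^\#\|_{p/\delta}$ and the maximal theorem now give \eqref{strong}.

\section{Testing on lacunary sums}\label{SecLac}

Here we prove the remaining assertions of Theorem \ref{T1}. Fix a simple pattern with $B_s=\{i_s,i_s'\}$, data $x$ of length $K$, and forms $\Lambda_k\in\M$. Choose unimodular $\zeta_k$ so that the left side of \eqref{tri} equals
\[
\Sigma=\sum_{k_0}\sum_{k_1,\dots,k_r<k_0}\zeta_{k_0}\Lambda_{k_0}[x_\k].
\]
Let $v\in\R^d$ be a unit vector. Let $\xi^0\in\Gamma$ have entries $v$ and $-v$ at $i_0$ and $i_0'$, and $0$ elsewhere. Take $\theta\in C_c^\infty(\Gamma)$ equal to $1$ on $\{|\xi-\xi^0|\leq1/8\}$ and supported in $\{|\xi-\xi^0|<1/4\}$. Let $A$ be a large power of two, depending on $N$, and put
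\[
\lambda_{s,k}=A^{Nk+s},\qquad m(\xi)=\sum_{k=1}^K\zeta_k\theta(\xi/\lambda_{0,k})\Lambda_k.
\]
The summands live in distinct dyadic annuli, so a fixed multiple of $m$ lies in $\CM_K(\M)$.

Take a nonzero $\chi\geq0$ in $\mathcal S(\R^d)$ with $\widehat\chi$ supported in the unit ball. With independent signs $\eps_{s,k}$, define
\begin{align*}
f_{i_s}(y)&=\chi(y)\sum_k\eps_{s,k}\,\e(\lambda_{s,k}v\cdot y)\,x^{i_s}_k,\\
f_{i_s'}(y)&=\chi(y)\sum_k\eps_{s,k}\,\e(-\lambda_{s,k}v\cdot y)\,x^{i'_s}_k,
\end{align*}
and $f_i=\chi x^i$ for the other $i$. The H\"older, Kahane--Khintchine and contraction inequalities give $\E\prod_i\|f_i\|_{p_i}\lesssim\|x\|_\pi$.

Let $\xi^\k\in\Gamma$ have entries $\lambda_{s,k_s}v$ and $-\lambda_{s,k_s}v$ at $i_s$ and $i'_s$, and $0$ elsewhere. Averaging over the signs leaves only diagonal terms within each pair, so
\[
\E\Lambda_m(f_1,\dots,f_N)=\sum_\k\int_\Gamma m(\xi^\k+\eta)[x_\k]\prod_i\widehat\chi(\eta_i)\d\eta.
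\]
Here $|\eta|\leq\sqrt N$. For $s\geq1$, we have $\lambda_{s,k_s}\leq\lambda_{0,k_0}/A$ if $k_s<k_0$, and $\lambda_{s,k_s}\geq A\lambda_{0,k_0}$ otherwise. Moreover, the $i_0$-th entry shows that only the term $k=k_0$ of $m$ can be nonzero at $\xi^\k+\eta$. Therefore $m(\xi^\k+\eta)=\zeta_{k_0}\Lambda_{k_0}$ if $k_1,\dots,k_r<k_0$, and $m(\xi^\k+\eta)=0$ otherwise. It follows that
\[
\Sigma\int\chi^N=\E\Lambda_m(f_1,\dots,f_N)\lesssim\|\Lambda_m\|\,\|x\|_\pi,
\]
which proves the lower bounds in \eqref{equiv}.

Suppose that $\T(\M)=\infty$, and choose $m^j\in\CM(\M)$ with $\|\Lambda_{m^j}\|\to\infty$. The map $c\mapsto\|\Lambda_{\sum c_jm^j}\|$ is a supremum of continuous seminorms on $\ell^1$. By the uniform boundedness principle it is infinite at some $c$ in the unit ball, and $\sum_jc_jm^j\in\CM(\M)$.

If $\M=\{\id\}$, absorb $\zeta_k$ into $x^{i_0}_k$ and use the symbol $\theta(\sqrt2\,\xi/|\xi|)\,\id$ instead of $m$. At $\xi^\k+\eta$ it equals $\id$ if $k_1,\dots,k_r<k_0$. Otherwise it vanishes, because then $|\xi_{i_0}|\lesssim|\xi|/A$. This symbol depends only on $B_0$, so it is unbounded whenever \eqref{tri} fails for some pattern beginning with $B_0$. \qed

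\section{Proof of Theorem \ref{T2}}\label{SecCot}

\subsection{Upper bounds}
Fix a simple pattern with $r\geq1$ and $B_s=\{i_s,i_s'\}$. Normalize all the factors of $\|x\|_\pi$ to be $1$.

For \eqref{log}, let $D(t)=\sum_{a=1}^K\e(-at)$, so that $\int_0^1|D|\lesssim\log K$. By \eqref{diag},
\[
\sum_{j<k}x^{i_s}_j\otimes x^{i'_s}_j=\int_0^1D(t)\e(kt)\,\E\Big(\sum_{j=1}^K\eps_j\e(-jt)x^{i_s}_j\Big)\otimes\Big(\sum_{j=1}^K\eps_jx^{i'_s}_j\Big)\d t.
\]
The vectors on the right do not depend on $k$. Use this formula for $s=1,\dots,r$, with independent signs, and apply the definition of $\RR(\M)$. This bounds the left side of \eqref{tri} by $C(\log K)^r\RR(\M)$. Since $r\leq\lfloor N/2\rfloor-1$, \eqref{log} follows.

Now assume (a), and choose $q_i>q(\X_i)$ for which the inequalities in (a) remain true. Write $\|x\|_I$ for the $\Rad$ norm of the restriction of $x$ to $I$. For disjoint intervals $I$, apply the cotype inequality to the vectors $\sum_{k\in I}\eps_kx^i_k$ and average. This gives
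\begin{equation}\label{cot}
\sum_I\|x^i\|_I^{q_i}\lesssim1.
\end{equation}
Let $Y$ be the projective tensor product of the $\X_i$ with $i\notin B_0$. With $\zeta_k$ as in Section \ref{SecLac}, put
\begin{align*}
P_k&=\sum_{j<k}\zeta_j\Lambda_j[x^{i_0}_j,x^{i'_0}_j,\,\cdot\,]\in Y^*,\\
V_k&=\bigotimes_{s=1}^r\Big(\sum_{j<k}x^{i_s}_j\otimes x^{i'_s}_j\Big)\otimes\bigotimes_{i\notin\bigcup B_s}x^i\in Y.
\end{align*}
For $I=[a,b)$, the definition of $\RR(\M)$ and \eqref{diag} give
\[
\|P_b-P_a\|\leq\RR(\M)\|x^{i_0}\|_I\|x^{i_0'}\|_I,\qquad\|V_b-V_a\|\leq\sum_{s\geq1}\|x^{i_s}\|_I\|x^{i'_s}\|_I.
\]
Put $1/v_s=1/q_{i_s}+1/q_{i'_s}$ and $v=\max_{s\geq1}v_s$. By \eqref{cot}, $P$ has $v_0$-variation $O(\RR(\M))$ and $V$ has $v$-variation $O(1)$. By (a), $\vartheta:=1/v_0+1/v>1$.

For a partition $1=t_0<\dots<t_{J+1}=K+1$, consider $\sum_{a=0}^J\l P_{t_{a+1}}-P_{t_a},V_{t_a}\r$. The finest partition gives the left side of \eqref{tri}, and the coarsest gives $0$. Removing an interior point $t_a$ changes the sum by $\l P_{t_{a+1}}-P_{t_a},V_{t_a}-V_{t_{a-1}}\r$. By H\"older's inequality, this is $O(J^{-\vartheta}\RR(\M))$ for some $a$. Remove such points one at a time. Since $\sum_JJ^{-\vartheta}<\infty$, we obtain (b). Clearly (b) implies (c).

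\subsection{Lower bounds}
We use the Maurey--Pisier theorem \cite{MP}: an infinite-dimensional real Banach space contains $2$-isomorphic copies of $\ell^p_K$ for all $K$, where $p$ is the supremum of its types.

\begin{lemma}\label{vectors}
Let $\X$ be an infinite-dimensional UMD space and $q=q(\X)$. For each $K$ there are $x_1,\dots,x_K\in\X$ and $x_1^*,\dots,x^*_K\in\X^*$ such that
\[
\l x_k,x_k^*\r=1,\qquad\|x\|_\Rad\lesssim K^{1/q},\qquad\|(\l y,x^*_k\r)_k\|_{\ell^q}\lesssim\|y\|\quad(y\in\X).
\]
\end{lemma}

\begin{proof}
Since $\X$ is $K$-convex, the supremum of the types of $\X^*$ is $q'$. Choose $x_k^*$ with $\|c\|_{q'}\leq\|\sum c_kx^*_k\|\leq2\|c\|_{q'}$ for real $c$. The third assertion follows by duality.

The real functional $\sum\eps_kc_kx^*_k\mapsto\sum c_k$ has norm at most $K^{1/q}$ on a subspace of $L^2(\{\pm1\}^K;\X^*)$. By Hahn--Banach and reflexivity, there is $g\in L^2(\{\pm1\}^K;\X)$ with $\|g\|_2\leq K^{1/q}$ and $\operatorname{Re}\l\E\eps_kg,x_k^*\r=1$. By $K$-convexity, $\|(\E\eps_kg)_k\|_\Rad\lesssim K^{1/q}$. Let $x_k$ be $\E\eps_kg$ divided by $\l\E\eps_kg,x_k^*\r$, a number of modulus at least $1$.
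\end{proof}

\begin{lemma}\label{lower}
Let $r\geq1$ and $2r+2\leq N$. Suppose that all $\X_i$ are infinite-dimensional and that $\sigma:=\sum_{i\leq2r+2}1/q(\X_i)\leq1$. For each $K\geq2$ there is a form $\id$ with $\|\id\|\lesssim1$ and $\T_K(\{\id\})\gtrsim(\log K)^r$.
\end{lemma}

\begin{proof}
Let $B_s=\{2s+1,2s+2\}$ for $0\leq s\leq r$. For $i\leq2r+2$ take $x^i_k$ and $x^{i*}_k$ from Lemma \ref{vectors}. For the other $i$ take unit vectors with $\l x^i,x^{i*}\r=1$. Given signs $\eps^i_k$, define
\begin{gather*}
\id_\eps[y^1,\dots,y^N]=K^{\sigma-1}\sum_{k=1}^Ku^0_k\prod_{s=1}^r(Hu^s)_k\prod_{i>2r+2}\l y^i,x^{i*}\r,\\
u^s_k=\prod_{i\in B_s}\eps^i_k\l y^i,x^{i*}_k\r\quad(1\leq k\leq K).
\end{gather*}
With $1/v_s=\sum_{i\in B_s}1/q(\X_i)\in(0,1)$, we have $\|u^s\|_{v_s}\lesssim\prod_{i\in B_s}\|y^i\|$. The boundedness of $H$ on $\ell^{v_s}$ and H\"older's inequality on $K$ points give $\|\id_\eps\|\lesssim1$.

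Test $\id_\eps$ on the data $x^\eps$ formed by the sequences $(\eps^i_kx^i_k)_k$ and the vectors $x^i$. Then $\|x^\eps\|_\pi\lesssim K^\sigma$. Averaging over the signs gives
\[
\E\sum_{k_0}\sum_{k_1,\dots,k_r<k_0}\id_\eps[x^\eps_\k]=K^{\sigma-1}\sum_{k=1}^K\Big(\sum_{j<k}\frac1{k-j}\Big)^r\gtrsim K^\sigma(\log K)^r.
\]
So some choice of signs works.
\end{proof}

Taking $r=\lfloor N/2\rfloor-1$ proves the sharpness of \eqref{log}; for $N=3$ there is nothing to prove. If (a) fails, relabel the spaces and take $r=1$. Then $\id\mapsto\T(\{\id\})$ is unbounded on the unit ball of $\B$. It is a supremum of continuous seminorms, so by the uniform boundedness principle it is infinite at some $\id$. Thus (c) fails. \qed

\section{Proof of Theorem \ref{T3}}\label{SecCZ}

Smooth homogeneous scalar multipliers are Calder\'on--Zygmund operators \cite{GT}, so necessity follows from Theorem \ref{T1}. Assume from now on that $\T(\{\id\})<\infty$; implied constants may depend on this quantity.

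We use the representation theorem of \cite{DLMV2}, in the scalar form recalled in \cite[Section 2]{DLMV1}. If the kernel of $T$ has H\"older exponent $\alpha$, then the form of $T$ is a constant multiple of an average over dyadic grids of
\[
\sum_{\kappa\in\Z_{\geq0}^N}2^{-\alpha\max_i\kappa_i/2}\,U_\kappa.
\]
Each $U_\kappa$ is a sum of boundedly many shifts of complexity $\kappa$ and, if $\kappa=0$, paraproducts. These forms are recalled below. We bound their extensions polynomially in $\kappa$, uniformly in the grid. By approximation, only finitely many of their coefficients are nonzero. Let $\F_k$ be generated by the dyadic cubes of side $2^{-k}$.

\subsection{Shifts}
The extension of a shift is
\[
\sum_Q\sum_{Q_1,\dots,Q_N}a_{Q,(Q_i)}\,\id\big[\l f_1,\tilde h_{Q_1}\r,\dots,\l f_N,\tilde h_{Q_N}\r\big],\quad|a_{Q,(Q_i)}|\leq\frac{\prod_i|Q_i|^{1/2}}{|Q|^n}.
\]
Here $Q_i\subset Q$ has side $2^{-\kappa_i}\ell(Q)$. For two fixed indices $i$, $\tilde h_{Q_i}$ is a cancellative $L^2$-normalized Haar function. For the others, $\tilde h_{Q_i}=|Q_i|^{-1/2}\mathbf 1_{Q_i}$.

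Put $\Delta^a_Qf=\mathbf 1_Q(E_{k+a+1}f-E_{k+a}f)$ when $\ell(Q)=2^{-k}$. In the pairings above, $f_i$ may be replaced by $\Delta_Q^{\kappa_i}f_i$ in the cancellative slots, and by $\l f_i\r_Q+\sum_{a<\kappa_i}\Delta_Q^af_i$ in the others. So the form is a sum of at most $\prod_i(1+\kappa_i)$ terms
\[
\sum_Q|Q|^{1-N}\int_{Q^N}b_Q(y)\,\id\big[F^1_Q(y_1),\dots,F^N_Q(y_N)\big]\d y,\qquad|b_Q|\leq1.
\]
In each term, $F^i_Q=\Delta^{a_i}_Qf_i$ with $a_i\leq\kappa_i$ for $i$ in a set $S$ with $|S|\geq2$, and $F^i_Q=\l f_i\r_Q$ for $i\notin S$.

Choose points $y^i_Q$ independently and uniformly in $Q$. Put
\[
g^i_k=\sum_{\ell(Q)=2^{-k}}\mathbf 1_Q\,F^i_Q(y^i_Q),
\]
and multiply by $b_Q(y^1_Q,\dots,y^N_Q)$ on $Q$ in one slot of $S$. The term is then $\E_y\sum_k\int\id[g^1_k,\dots,g^N_k]\d x$. For fixed $y$, all $g^i_k$ are $\F_k$-measurable, and $g^i_k=E_kf_i$ for $i\notin S$. For $i\in S$ we use the decoupling inequality \cite[Theorem 6]{HH} on each residue class of generations modulo $a_i+1$. With the contraction principle, it gives
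\[
\big(\E_y\|g^i\|^{p_i}_{L^{p_i}(\Rad)}\big)^{1/p_i}\lesssim(1+a_i)\|f_i\|_{p_i}.
\]
Proposition \ref{mart} and H\"older's inequality in $y$ bound the shift by $C\prod_i(1+\kappa_i)^2\|f_i\|_{p_i}$.

\subsection{Paraproducts}
Up to a permutation of the slots, the extension of a paraproduct is
\begin{equation}\label{para}
\sum_Ra_R\,\id\big[\l f_1\r_R,\dots,\l f_n\r_R,\l f_N,h_R\r\big],\qquad\sum_{R\subset Q}|a_R|^2\leq|Q|\quad\text{for all }Q.
\end{equation}
We treat the coefficients as an additional scalar entry, with index $0$.

\begin{lemma}\label{scalar}
The form $\id'[\beta,x^1,\dots,x^N]=\beta\,\id[x^1,\dots,x^N]$ on $\C\times\X_1\times\dots\times\X_N$ satisfies $\T(\{\id'\})\lesssim\T(\{\id\})$.
\end{lemma}

\begin{proof}
Patterns not containing $0$ are immediate. Suppose that $B_s=\{0,i\}$. For an interval $I$ we have
\[
\sum_{k\in I}\beta_kx^i_k=\E[G_Iy],\qquad G_I=\sum_{k\in I}\eps_k\beta_k,\quad y=\sum_k\eps_kx^i_k.
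\]
Doob's inequality gives $\E[\max_I|G_I|\,\|y\|]\lesssim\|\beta\|_2\|x^i\|_\Rad$. If $s\geq1$, use this with $I=[1,k_0)$, and apply \eqref{tri} for $\id$ with $B_s$ deleted and $y$ in slot $i$.

If $s=0$, remove the absolute values in \eqref{tri} by changing the arguments of the $\beta_k$. The case $r=0$ follows with $I=[1,K]$. For $r\geq1$, split the sum according to $j=\max\{k_1,\dots,k_r\}$ and the set $J=\{s\geq1:k_s=j\}$. Sum first over $k_0\in I=(j,K]$. For each $J$, apply Lemma \ref{blocks} to $\id$, with first block $\bigcup_{s\in J}B_s$, further blocks $B_s$ for $s\geq1$ outside $J$, and $y$ in slot $i$.
\end{proof}

The form \eqref{para} equals $\sum_k\int\id'[\beta_k,E_kf_1,\dots,E_kf_n,g_k]\d x$, where
\[
\beta_k=\sum_{\ell(R)=2^{-k}}a_R\frac{\mathbf 1_R}{|R|^{1/2}},\qquad g_k=\sum_{\ell(R)=2^{-k}}\l f_N,h_R\r\frac{\mathbf 1_R}{|R|^{1/2}}.
\]
Both are $\F_k$-measurable, and $\|g\|_{L^{2N}(\Rad)}\lesssim\|f_N\|_{2N}$ by unconditionality of the Haar system. By Lemma \ref{scalar} and Proposition \ref{mart}, any subsum of \eqref{para} over cubes $R\subset Q$ is
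\begin{equation}\label{local}
\lesssim|Q|^{1/2}\prod_i\|f_i\mathbf 1_Q\|_{2N}.
\end{equation}

Now select stopping cubes, starting from the maximal $R$ with $a_R\neq0$. The successors of $Q$ are the maximal $Q'\subset Q$ with $\l\|f_i\|\r_{Q'}>2N\l\|f_i\|\r_Q$ for some $i$. They cover at most half of $Q$. Consider the $R\subset Q$ contained in no successor. Their terms in \eqref{para} are unchanged if each $f_i$ is replaced by its average on each successor. The modified $f_i$ is $O(\l\|f_i\|\r_Q)$ on $Q$. By \eqref{local}, these terms sum to $O(|Q|\prod_i\l\|f_i\|\r_Q)$. Summing over the stopping cubes bounds \eqref{para} by $C\int\prod_iMf_i\lesssim\prod_i\|f_i\|_{p_i}$. \qed

\section{The RMF property of UMD spaces}\label{SecRMF}

For a subset $A$ of a Banach space $\X$, put
\[
\RR_\X(A)=\sup\Big\{\|(\lambda_jy_j)_j\|_\Rad:y_j\in A,\ \sum_j|\lambda_j|^2\leq1\Big\}.
\]
The RMF property of \cite{HMP} is inequality \eqref{rmf} below for the dyadic filtration. By \cite[Lemma 3.2]{DO}, the nontangential RMF property for this $\RR$-bound follows from \eqref{ntrmf}.

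\begin{theorem}\label{T4}
Let $\X$ be a UMD space and $1<p<\infty$. For every $\sigma$-finite filtration,
\begin{equation}\label{rmf}
\big\|\RR_\X\{E_kf:k\in\Z\}\big\|_p\lesssim\|f\|_{L^p(\X)}.
\end{equation}
Moreover, for every $\phi\in\mathcal S(\R^d)$ and $a>0$,
\begin{equation}\label{ntrmf}
\big\|x\mapsto\RR_\X\{t^{-d}\phi(\cdot/t)*f(y):|y-x|<at\}\big\|_p\lesssim_{\phi,a}\|f\|_{L^p(\R^d;\X)}.
\end{equation}
\end{theorem}

The proof combines the stopping times used for L\'epingle's inequality \cite{PX} with the Rademacher--Menshov decomposition. The link to $\RR$-bounds is an interpolation inequality. For a finite sequence $y=(y_k)$ in $\X$, let
\[
\mathcal V(y)=\sup_{t_0\leq t_1\leq\cdots}\|(y_{t_{j+1}}-y_{t_j})_j\|_\Rad.
\]

\begin{lemma}\label{interp}
If $\X$ has finite cotype, then $\RR_\X\{y_k\}\lesssim\|y\|_\infty+\big(\|y\|_\infty\mathcal V(y)\big)^{1/2}$. Also $\RR_\X\{y_k\}\lesssim\|y\|_\Rad$.
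\end{lemma}

\begin{proof}
Finite cotype makes Rademacher and Gaussian sums comparable. After collecting repeated vectors, it suffices to bound $\sum_k\gamma_k\lambda_ky_k$ in $L^2$, where the $\gamma_k$ are independent standard Gaussians, $\lambda_k\geq0$ and $\sum\lambda_k^2=1$. The second assertion is then the contraction principle.

For the first, let $t$ be the nondecreasing function on $[0,1)$ that takes the value $k$ on an interval of length $\lambda_k^2$. Let $W$ be a Brownian motion and let $W(I)$ be its increment over $I$. Put
\[
G_j=\sum_{|I|=2^{-j}}W(I)\,y_{t(\inf I)},
\]
where $I$ runs over dyadic subintervals of $[0,1)$. Then $G_j$ converges in $L^2$ to a copy of $\sum\gamma_k\lambda_ky_k$, and $\|G_0\|_{L^2}\leq\|y\|_\infty$. If $I^+$ is the right half of $I$, then
\[
G_{j+1}-G_j=\sum_{|I|=2^{-j}}W(I^+)\big(y_{t(\inf I^+)}-y_{t(\inf I)}\big).
\]
The increments of $y$ here are over non-overlapping time intervals. Hence
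\[
\|G_{j+1}-G_j\|_{L^2}\lesssim\min\{2^{j/2}\|y\|_\infty,\,2^{-j/2}\mathcal V(y)\}.
\]
Summing over $j\geq0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{rmf}]
By monotone convergence, it suffices to treat $f_k=E_kf$ for $1\leq k\leq K$. Put $f_0=0$. For each $m\geq0$, define stopping times by $\tau_0=0$ and
\[
\tau_{j+1}=\inf\{k>\tau_j:\|f_k-f_{\tau_j}\|>2^{-m}\}.
\]
Let $J_m$ be the number of $j\geq1$ with $\tau_j<\infty$. Put $u_j=f_{\tau_j\wedge K}$, and let $f^m_k=u_j$ for $\tau_j\leq k<\tau_{j+1}$. Thus $\|f_k-f^m_k\|\leq2^{-m}$. For $b\geq0$ define
\[
S_{m,b}=\big\|(u_{(a+1)2^b}-u_{a2^b})_{a\geq0}\big\|_\Rad.
\]
Optional stopping and the UMD property give $\|S_{m,b}\|_p\lesssim\|f\|_p$, uniformly in $m$ and $b$. By Doob's and Chebyshev's inequalities, the set
\[
G=\Big\{\max_k\|f_k\|\leq1,\ \ S_{m,b}\leq(1+m+b)^2\text{ for all }m,b\geq0\Big\}
\]
therefore satisfies $\mu(G^c)\lesssim\|f\|_p^p$.

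Fix a point of $G$. If $\X$ has cotype $q$, then $2^{-m}J_m^{1/q}\lesssim S_{m,0}$. Hence $\log(1+J_m)\lesssim1+m$. Every interval of integers in $(0,J_m]$ is a disjoint union of intervals $(a2^b,(a+1)2^b]$ with $2^b\leq J_m$, at most two for each $b$. Apply this to each increment in the definition of $\mathcal V(f^m)$. Disjoint intervals produce distinct dyadic pieces, so the contraction principle gives
\[
\mathcal V(f^m)\leq2\sum_{2^b\leq J_m}S_{m,b}\lesssim(1+m)^3.
\]
On $G$ we have $f^0=0$, so $f_k=\sum_{m\geq1}(f^m_k-f^{m-1}_k)$. The $m$-th term has norm at most $3\cdot2^{-m}$. Lemma \ref{interp} yields
\[
\RR_\X\{f_k\}\lesssim\sum_{m\geq1}\big(2^{-m}+2^{-m/2}(1+m)^{3/2}\big)\lesssim1\qquad\text{on }G.
\]
By homogeneity, the sublinear operator $f\mapsto\RR_\X\{E_kf\}$ is of weak type $(p,p)$ for every $1<p<\infty$. Marcinkiewicz interpolation gives \eqref{rmf}.
\end{proof}

\begin{proof}[Proof of \eqref{ntrmf}]
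Let $h\in\mathcal S(\R^d)$ and let $F\subset\Z$ be finite. With $\rho$ and $Z_k$ as in Section \ref{SecPPpf}, write
\[
h_k*f(x)=\widehat h(0)\,\rho_k*f(x-Z_k)+\psi^{(k)}_k*f(x),\qquad\psi^{(k)}=h-\widehat h(0)\rho(\cdot-2^kZ_k).
\]
After translating $x$ by $Z_{\min F}$, the first term is a multiple of the martingale \eqref{heat}, and \eqref{rmf} applies. The second is controlled by Lemma \ref{interp} and \eqref{LP}. Averaging over the $U_j$ and letting $F\uparrow\Z$ gives
\begin{equation}\label{radial}
\big\|\RR_\X\{h_k*f:k\in\Z\}\big\|_p\lesssim\|h\|_*\|f\|_p.
\end{equation}
Each vector in \eqref{ntrmf} equals $\varphi_k*f(x)$ for some $k\in\Z$ and some $\varphi$ in a fixed bounded subset of $\mathcal S(\R^d)$. Expand $\varphi$ in Hermite functions $h^\nu$. The coefficients decay rapidly, uniformly over that subset, while $\|h^\nu\|_*$ grows polynomially. By the contraction principle, the maximal function in \eqref{ntrmf} is at most
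\[
C_A\sum_\nu(1+|\nu|)^{-A}\,\RR_\X\{h^\nu_k*f(x):k\in\Z\}
\]
for every $A$. Now apply \eqref{radial}.
\end{proof}

\begin{remark}\label{remRMF}
Theorem 1 of \cite{DO} requires \eqref{ntrmf} with $\RR_\X$ replaced by the $\RR$-bound of the bilinear forms $\id[\cdot,\cdot,c]$ on $\X_1\times\X_2$. This can fail for UMD spaces. Let $u$ range over the finitely supported sequences whose nonzero entries are fourth roots of unity. On $\X_1=\X_2=\ell^2(\ell^4)$ and $\X_3=\ell^2$, the form
\[
\id[a,b,c]=\sum_u\sum_ka_{u,k}\,b_{u,k}\,H(uc)_k
\]
is bounded. Let $d=1$, let $e_j$ be the unit vectors, and put $f(x)=\chi(x)\sum_{j\leq K}\e(8^jx)e_j$, with $\chi$ as in Section \ref{SecLac}. Choose $\phi$ with $\widehat\phi=1$ on $[-1/4,1/4]$ and $\widehat\phi=0$ off $[-1/2,1/2]$. Then $\phi_{3k}*f$ is the partial sum of $f$ over $j<k$.

For each $x$, choose $u$ with $\operatorname{Re}(u_j\e(8^jx))\geq1/2$ for $j\leq K$. Then
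\[
\Big|\sum_{k\leq K}\id[e_{u,k},e_{u,k},\phi_{3k}*f(x)]\Big|\gtrsim\chi(x)K\log K,\qquad\|(e_{u,k})_{k\leq K}\|_\Rad=K^{1/4}.
\]
So the maximal function at $x$ is $\gtrsim\chi(x)K^{1/2}\log K=\|f(x)\|\log K$.
\end{remark}

\end{document}
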